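# Ramification of Preimage Curves, Bifurcation, and the Arboreal Finite Index Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the arboreal finite index problem for non-isotrivial rational maps $f$ of every degree over function fields of characteristic zero. The Galois group of the iterated preimages of a point $a$ has finite index in the automorphism group of the tree exactly when three conditions hold: the iterated monodromy group of $f$ is full, $a$ is not postcritical, and $(a,a)$ lies on no periodic curve of $f\times f$ other than the diagonal. The last condition is automatic if $a$ is not preperiodic.

The proof develops the principle of Ji and Xie that bifurcation forces curves of small height to ramify. We locate this ramification using a braid inequality, the Hodge index theorem, and limits of woven discs.

## 1. Introduction

### 1.1. Arboreal Galois groups

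Let $\mathbf k$ be a field of characteristic zero, let $K$ be a finitely generated extension of $\mathbf k$, and let $f\in K(z)$ have degree $d\ge2$. We call $f$ *isotrivial* if it is conjugate over $\overline K$ to a map defined over $\overline{\mathbf k}$. The main example is $K=\mathbb C(B)$ for a curve $B$, where $f$ is a one-parameter family $(f_t)$.

A point is *wandering* if it is not preperiodic. It is *postcritical* if it equals $f^n(c)$ for a critical point $c$ and some $n\ge1$. For $a\in\mathbb P^1(K)$, set
$$K_n=K(f^{-n}(a)),\qquad G(f,a)=\varprojlim \operatorname{Gal}(K_n/K).$$
If $a$ is not postcritical, its iterated preimages form a $d$-ary rooted tree $\mathcal T$, and $G(f,a)\subset\operatorname{Aut}\mathcal T$. For any $a$, the *index* of $G(f,a)$ means $\sup_n|\operatorname{Aut}\mathcal T_n|/[K_n:K]$, where $\mathcal T_n$ is the $d$-ary tree of depth $n$.

The following problem asks for a dynamical analogue of Serre's open image theorem; see [Jo] and [BT, Question 2.1].

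**Problem 1.1** (Finite index problem). For which $(f,a)$ does $G(f,a)$ have finite index in $\operatorname{Aut}\mathcal T$?

### 1.2. Main results

Let $z$ be transcendental over $K$. The *iterated monodromy group* of $f$ is
$$\mathcal G=\varprojlim\operatorname{Gal}\big(\overline K(f^{-n}(z))/\overline K(z)\big).$$
It is a topological invariant of the covers $f^n$ and does not involve $a$.

By a *curve* in $\mathbb P^1\times\mathbb P^1$ we mean an irreducible curve over $\overline K$ which dominates both factors. It is called periodic or preperiodic with respect to $f\times f$.

**Definition 1.2.** A point $a$ is *symmetric* if $(a,a)$ lies on a periodic curve other than the diagonal.

Periodic points are symmetric, by the graph of an iterate. So are the fixed points of a non-trivial Möbius map commuting with $f$. Every symmetric point is preperiodic, because the curve meets the diagonal in a finite set which is invariant under an iterate.

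**Theorem 1.3** (Finite index theorem). *Let $f$ be non-isotrivial and let $a\in\mathbb P^1(K)$. Then $G(f,a)$ has finite index in $\operatorname{Aut}\mathcal T$ if and only if $\mathcal G=\operatorname{Aut}\mathcal T$ and $a$ is neither postcritical nor symmetric.*

We prove a more general statement. Let $W\subset S_d$ be the Galois group of $f^{-1}(z)$ over $\overline K(z)$. After a finite extension of $K$, it is also the Galois group over $K(z)$. Our groups then embed in the iterated wreath product $[W]^\infty=\varprojlim[W]^n$, and the index is defined as before.

**Theorem 1.4.** *Let $f$ be non-isotrivial, with Galois group $W$ over both $K(z)$ and $\overline K(z)$. Then $G(f,a)$ has finite index in $[W]^\infty$ if and only if $\mathcal G=[W]^\infty$ and $a$ is neither postcritical nor symmetric.*

In the usual cases the condition on $\mathcal G$ can be read from the critical orbits.

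**Corollary 1.5.** *Let $f$ be non-isotrivial.*

1. *Suppose $f$ has $2d-2$ critical points with infinite, pairwise disjoint orbits. Then $G(f,a)$ has finite index in $\operatorname{Aut}\mathcal T$ for every wandering, non-postcritical $a$.*
2. *Suppose $d=2$, with critical points $c_1,c_2$, and $a$ is wandering and not postcritical. Then the index is finite if and only if $f^n(c_1)\ne f^n(c_2)$ for all $n$.*
3. *Suppose $f$ is a polynomial with $d-1$ finite critical points whose orbits are infinite and pairwise disjoint. Then the index is finite if and only if $a$ is neither periodic nor postcritical. The same criterion holds for $z^d+c$ and $[\mathbb Z/d]^\infty$ when $K$ contains the $d$-th roots of unity.*

**Remark 1.6.** We do not treat number fields, isotrivial maps, or positive characteristic. When $\mathcal G\neq[W]^\infty$, we do not decide whether $G(f,a)$ is open in the smaller generic group.

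### 1.3. Previous results

(i) Odoni [Od] showed that the group is full for a polynomial with independent transcendental coefficients. Criteria for $\mathcal G$ to be full were given by Juul–Kurlberg–Madhu–Tucker [JKMT], and in degree two by Pink [Pi].

(ii) Bridy–Tucker [BT] treated cubic polynomials over function fields of curves over $\overline{\mathbb Q}$. Their criterion includes the hypothesis of *eventual stability*, that the number of Galois orbits on $f^{-n}(a)$ is bounded; see Jones–Levy [JL].

(iii) Over the same fields, Bridy–Doyle–Ghioca–Hsia–Tucker [BDGHT] settled the case $z^q+c$ with $q$ a prime power.

(iv) Jones [Jo, Conjecture 3.11] conjectured a criterion for quadratic rational maps over global fields. Corollary 1.5(2) is its analogue for our fields and wandering $a$. Over number fields, the criteria for quadratic and cubic polynomials in [BT] and [JKL] depend on the $abc$ and Vojta conjectures. Eventual stability can fail there for non-periodic points [TZ].

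We know of no earlier criterion covering all rational maps of a given degree, even degree two.

### 1.4. Strategy of the proof

We reduce to $K=\mathbb C(B)$. A Galois orbit in $f^{-n}(a)$ is then a preimage curve in $B\times\mathbb P^1$. A transverse crossing of this curve with a postcritical curve gives an inertia element. As in [BT], we want inertia elements supported above a single vertex of the tree. This requires two things.

First, every preimage curve must have many transverse crossings, however small its degree might be. Ji and Xie [JX1] proved that bifurcation forces the genus of small curves to grow faster than their degree. Their idea is that a small curve with little ramification moves holomorphically, and an active critical point cannot coexist with such a motion. We make this quantitative. Lack of ramification produces many tangencies with a critical value, and a braid inequality bounds the number of tangencies.

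Second, two critical orbits should rarely meet $a$ at the same parameter. Here we use the woven structure of curves of bounded genus, as in [Du] and [JX1]. The graphs of the maps $t\mapsto f_t^j(u(t))$ consist mostly of nearly vertical discs. Many simultaneous crossings would produce local symmetries of a maximal entropy measure. These are algebraic, and Bézout's theorem then gives a contradiction. Passing from parameter space to local symmetries is also the method of [JX3]; our version needs no arithmetic equidistribution.

### 1.5. Organization of the paper

Section 2 contains the height estimates and Section 3 the braid inequality. Section 4 produces transverse crossings, and Section 5 bounds simultaneous crossings. The main results are proved in Section 6.

## 2. Background on heights

In Sections 2–5, $K=\mathbb C(B)$ for a smooth projective curve $B$ of genus $g_B$, and $f$ is non-isotrivial. The letter $C$ denotes positive constants which may change from line to line.

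### 2.1. Green functions

For each $t\in B$, fix an extension of $\operatorname{ord}_t$ to $\overline K$. Let $\delta_t(x,y)\in[0,\infty]$ be minus the logarithm of the $t$-adic chordal distance. It satisfies $\delta_t(x,z)\ge\min(\delta_t(x,y),\delta_t(y,z))$, and it is positive exactly when $x$ and $y$ have the same reduction.

A finite Galois-stable set $A\subset\mathbb P^1(\overline K)$ is a horizontal curve in $B\times\mathbb P^1$. For $u\in\mathbb P^1(K)\setminus A$, put
$$I_t(A,u)=\sum_{x\in A}\delta_t(x,u),\qquad p_t(A,u)=\max_{x\in A}\delta_t(x,u).$$
The integer $I_t(A,u)$ is the intersection number of $A$ and $u$ over $t$.

Let $h$ be the Weil height, so that $h(u)$ is the degree of $u:B\to\mathbb P^1$. Let $\hat h=h+O(1)$ be the canonical height. By Baker [Ba2], over each finite extension of $K$ only finitely many points have canonical height below some positive constant. In particular, wandering points have $\hat h>0$.

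Fix a finite non-empty set $S\subset B$ containing the places of bad reduction, and let $\Lambda=B\setminus S$. The dynamical Green function [BR, Chapter 10] has the form
$$g_t(x,y)=\delta_t(x,y)+\phi_t(x)+\phi_t(y),$$
where $\phi_t$ is bounded and vanishes for $t\in\Lambda$. Counting multiplicities,
$$\sum_{z\in f^{-1}(y)}g_t(x,z)=g_t(f(x),y).\tag{2.1}$$
Consequently
$$\delta_t(f(x),f(y))\ge\delta_t(x,y)-C,\qquad\text{with }C=0\text{ for }t\in\Lambda.\tag{2.2}$$
Summing over a finite Galois-stable set of pairs with $x\ne y$, we have
$$\sum_t\sum_{(x,y)}g_t(x,y)=\sum_{(x,y)}\big(\hat h(x)+\hat h(y)\big).\tag{2.3}$$
The same formula holds for $\delta_t$ and $h$.

### 2.2. Energy estimates

The next two lemmas are forms of the estimates of Baker [Ba1] and Favre–Rivera-Letelier [FR]. Put $g_t^R(x,y)=\min(\delta_t(x,y),R)+\phi_t(x)+\phi_t(y)$.

**Lemma 2.1.** *There are $C,\alpha>0$ such that for $t\in S$, $R\ge0$, points $x_i$ and real numbers $c_i$,*
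$$\sum_{i,j}c_ic_j\,g_t^R(x_i,x_j)\ge-Ce^{-\alpha R}\Big(\sum_i|c_i|\Big)^2.$$

*Proof.* The kernel $\min(\delta_t,R)$ is positive semidefinite, being the integral over $s\in[0,R]$ of the indicator functions of the equivalence relations $\delta_t>s$. So $g_t^R$ is positive semidefinite on measures of total mass zero.

Let $m=\lfloor R/C_1\rfloor$, where $C_1>0$ is a constant for (2.2). Choose distinct $w_1,\dots,w_q\in\mathbb C$ with $\delta_t(f^m(x_i),w_l)=0$ for all $i,l$. Let $\beta$ be the uniform probability measure on the preimages under $f^m$ of the $w_l$, with multiplicities.

By (2.2), truncation has no effect between $x_i$ and these preimages, nor between preimages of different $w_l$. Hence (2.1) gives
$$g_t^R(x_i,\beta)=O(d^{-m}),\qquad g_t^R(\beta,\beta)=O(d^{-m})+O((R+1)/q).$$
Apply positivity to $\sum c_i[x_i]-(\sum c_i)\beta$ and let $q\to\infty$. ∎

**Lemma 2.2.** *Let $A$ range over Galois-stable sets of cardinality $N\ge2$ for which $\sum_{x\in A}\hat h(x)$ is bounded. Let $t\in S$ and $R_N=2\alpha^{-1}\log N$.*

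1. *We have $\Pi_t:=\sum_{x\ne y\in A}(\delta_t(x,y)-R_N)^+\le CN\log N$.*
2. *Let $u\in\mathbb P^1(K)$. Along any sequence with $N\to\infty$ and $p_t(A,u)=o(N/\log N)$,*
$$\lim_{R\to\infty}\limsup\frac1N\sum_{x\in A}(\delta_t(x,u)-R)^+=0.$$

*Proof.* Let $E_t=\sum_{x,y\in A}g_t^{R_N}(x,y)$. Lemma 2.1 gives $E_t\ge-C$. Since $g_t\ge0$ on $\Lambda$, (2.3) gives $\sum_{t\in S}(E_t+\Pi_t)\le CN\log N$. So both $E_t$ and $\Pi_t$ are at most $CN\log N$.

For $R\le R_N$, the sum in (2) equals
$$\sum_x(\delta_t(x,u)-R_N)^++\sum_xg_t^{R_N}(x,u)-\sum_xg_t^R(x,u).$$
We bound the three terms.

Write $p=p_t(A,u)$ and $m(s)=\#\{x:\delta_t(x,u)>s\}$. Then $\int_{R_N}^\infty m(m-1)\,ds\le\Pi_t$. By Cauchy–Schwarz, the first term is at most $p+\sqrt{p\,\Pi_t}=o(N)$.

Apply Lemma 2.1 at $R_N$, with weight $1$ on $A$ and $-\sqrt N$ on $u$. It bounds the second term by $C\sqrt N\log N$.

Apply it at $R$, with weight $1$ on $A$ and $e^{-\alpha R/2}N$ on $u$, and use $g_t^R\le g_t^{R_N}$. This gives
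$$-\sum_x g_t^R(x,u)\le C(R+1)e^{-\alpha R/2}N+o(N).\qquad∎$$

## 3. Tangencies and braids

Let $\operatorname{Col}(A)$ be the set of $t\in B$ at which two distinct points of $A$ have the same reduction.

**Proposition 3.1.** *Let $A$ be Galois-stable with $\#A\ge2$, and let $u\in\mathbb P^1(K)\setminus A$. Then*
$$\sum_{t\in B}(p_t(A,u)-1)^+\le3h(u)+2\max_{x\in A}h(x)+2g_B+\#\operatorname{Col}(A).$$

This is a second main theorem with moving targets, in the spirit of Yamanoi [Ya]. What matters is that $\#A$ does not appear. The proof is a Milnor–Wood argument, like Morita's bound for sections of surface bundles; see [Bay].

We use the fractional Dehn twist coefficient $\omega$ on the braid group [Ma], [IK]. It is the translation number of the Nielsen–Thurston action on $\mathbb R$, and has the following properties.

- It is homogeneous and invariant under conjugation, and $|\omega(\beta\beta')-\omega(\beta)-\omega(\beta')|\le1$.
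- If $\Delta^2$ is the full twist, then $\omega(\Delta^{2l}\beta)=l+\omega(\beta)$.
- If $\beta$ fixes an essential arc with endpoints on the boundary of the punctured disc, then it has a fixed point in $\mathbb R$, so $\omega(\beta)=0$.

*Proof.* After a constant change of coordinates, $u\ne\infty$. Put $\zeta(x)=1/(x-u)$. For $x\ne y$ in $A$,
$$\operatorname{ord}_t(\zeta(x)-\zeta(y))=\delta_t(x,y)-\delta_t(x,u)-\delta_t(y,u)+2\delta_t(u,\infty).\tag{3.1}$$
Let $m_t$ be the minimum of these numbers.

Let $\Sigma_0$ consist of $\operatorname{Col}(A)$ and the poles of $u$, and let $\Sigma=\Sigma_0\cup\{t:p_t(A,u)>0\}$. Outside $\Sigma$, the $\zeta(x)$ are integral with distinct reductions, and $m_t=0$. They define a homomorphism from $\pi_1(B\setminus\Sigma)$ to the braid group on $\#A$ strands.

We claim that the braid $\gamma_t$ around $t\in\Sigma$ satisfies $\omega(\gamma_t)=m_t$. Take a local cover of some degree $l$, with coordinate $s$, on which all $\zeta(x)$ are meromorphic. After a common translation they take the form $s^{lm_t}b_x(s)$, where the $b_x$ are holomorphic and the $b_x(0)$ are not all equal. Thus $\gamma_t^l$ is conjugate to $\Delta^{2lm_t}\beta$, where $\beta$ is supported in at least two disjoint small discs, centered at the values $b_x(0)$. An arc separating these discs is fixed by $\beta$. This proves the claim.

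The surface relation expresses $1$ as a product of the $\gamma_t$ and of $2g_B$ braids whose $\omega$-values cancel in pairs. Hence
$$-\sum_tm_t\le2g_B+\#\Sigma.$$

Now choose $x\in A$ closest to $u$ at $t$. By the ultrametric inequality, some $y\in A$ has $\delta_t(x,y)\le\min_{y'\ne y''}\delta_t(y',y'')$. So (3.1) gives
$$-m_t\ge p_t(A,u)-\min_{y'\ne y''}\delta_t(y',y'')-2\delta_t(u,\infty).$$
Bound the minimum by the average over pairs, and sum over $t$. We obtain
$$\sum_tp_t(A,u)\le2h(u)+2\max_Ah+2g_B+\#\Sigma.$$
For $t\in\Sigma\setminus\Sigma_0$ we have $p_t(A,u)=I_t(A,u)\ge1$. Subtract one for each such $t$, and use $\#\Sigma_0\le\#\operatorname{Col}(A)+h(u)$. ∎

## 4. Ramification of preimage curves

In this section the critical points of $f$ are $K$-rational and at least one is wandering. The point $a$ is neither periodic nor postcritical.

Fix a *backward path* $(x_n)$, with $x_0=a$ and $f(x_{n+1})=x_n$. Let $\Gamma_n$ be the Galois orbit of $x_n$, and let $N_n=\#\Gamma_n$. Then $N_{n-1}$ divides $N_n$, and $N_n\le d^n$. Baker's theorem gives $N_n\to\infty$. Also $h(x_n)=O(1)$ and $\sum_{x\in\Gamma_n}\hat h(x)\le\hat h(a)$.

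A given point $v$ lies in $f^{-n}(a)$ for at most one $n$, which we ignore. A *cover* is a finite morphism $\pi:Y\to\mathbb P^1$ from a smooth projective geometrically connected curve over $K$. We say that $x_n$ *lifts* if $x_n\in\pi(Y(K(x_n)))$.

**Theorem 4.1.**

1. *If $v\in\mathbb P^1(K)$ is wandering, then $I_t(\Gamma_n,v)=1$ for at least $(\hat h(v)-o(1))N_n$ parameters $t\in\Lambda$.*
2. *If a cover has a wandering branch point, then $x_n$ lifts to it for only finitely many $n$.*

For $v\in\mathbb P^1(K)$, we measure tangency and proximity by
$$\tau_n(v)=\sum_{t\in\Lambda}(I_t(\Gamma_n,v)-1)^+,\qquad p_n(v)=\max_{t\in S}p_t(\Gamma_n,v).$$

### 4.1. Upper bounds for tangencies

**Lemma 4.2.** *There are integers $\kappa_t(k)\ge0$ for $t\in\Lambda$, non-decreasing in $k$, such that $\sum_t\kappa_t(k)\le CN_k$ and*
$$\sum_{x\in\Gamma_k\setminus\{x^*\}}\delta_t(x,x^*)\le\kappa_t(k)\qquad(x^*\in\Gamma_k).$$
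*In particular, $I_t(\Gamma_k,u)\le p_t(\Gamma_k,u)+\kappa_t(k)$.*

*Proof.* Define $\kappa_t(k)=\sum_l\sum_cI_t(\Gamma_l,c)$. Here $c$ runs over the critical points with multiplicity, and $l\le k$ runs over the levels with $N_l>N_{l-1}$. These $N_l$ add up to at most $2N_k$, so $\sum_t\kappa_t(k)\le CN_k$.

Write $x_l^*=f^{k-l}(x^*)$. For each $x\ne x^*$ there is a unique $l$ such that $y=f^{k-l}(x)$ is a sibling of $x_l^*$, meaning $y\ne x_l^*$ and $f(y)=f(x_l^*)$. For this $l$ we have $N_l>N_{l-1}$. By (2.1), the points $x$ above a given $y$ contribute at most $\delta_t(y,x_l^*)$.

The sum of $\delta_t(y,x_l^*)$ over all siblings equals $\sum_c\delta_t(x_l^*,c)$. Indeed, both are minus the logarithm of the chordal derivative of $f$ at $x_l^*$. For the first sum this follows from (2.1). For the second, factor the Jacobian of a normalized lift of $f$; its reduction is non-zero in characteristic zero. This proves the displayed bound.

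If $x^*$ is closest to $u$, then $\delta_t(x,u)\le\delta_t(x,x^*)$, which gives the last assertion. ∎

**Lemma 4.3.** *Fix $v\in\mathbb P^1(K)$.*

1. *There is $C_0$, independent of $M$, such that for $M\geq1$ and large $k$,*
$$\sum_{n=k-M}^k\tau_n(v)\le C_0N_k+O_M(1).$$
2. *If $n=k+j$ and $N_k\ge2$, then $\tau_n(v)+p_n(v)\le C(N_k+d^j)$.*

*Proof.* (1) Let $A=\bigcup_{n=k-M}^k\Gamma_n$ and $b_t=\sum_{i=1}^M\delta_t(f^i(a),a)$. Since $a$ is not periodic, $\sum_tb_t=O_M(1)$.

A collision at $t\in\Lambda$ within one level forces $\kappa_t(k)>0$. A collision between two levels forces $b_t>0$, by (2.2). Thus $\#\operatorname{Col}(A)\le CN_k+O_M(1)$.

For $t\in\Lambda$, (2.1) gives $I_t(\Gamma_n,v)\le\delta_t(f^n(v),a)$. For two levels $n<n'$ of $A$, (2.2) gives
$$\min\big(\delta_t(f^n(v),a),\delta_t(f^{n'}(v),a)\big)\le\delta_t(f^{n'-n}(a),a)\le b_t.$$
So $I_t(\Gamma_n,v)\le b_t$ for all levels but at most one. Using Lemma 4.2 for the remaining level,
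$$\sum_n(I_t(\Gamma_n,v)-1)^+\le(p_t(A,v)-1)^++\kappa_t(k)+Mb_t.$$
Sum over $t$ and apply Proposition 3.1.

(2) Put $u=f^j(v)$, so $h(u)\le Cd^j$. For $t\in\Lambda$, (2.1) and Lemma 4.2 give
$$I_t(\Gamma_n,v)\le I_t(\Gamma_k,u)\le p_t(\Gamma_k,u)+\kappa_t(k).$$
For $t\in S$, (2.2) gives $p_t(\Gamma_n,v)\le p_t(\Gamma_k,u)+Cj$. Apply Proposition 3.1 to $\Gamma_k$ and $u$, with $\#\operatorname{Col}(\Gamma_k)\le CN_k$. ∎

### 4.2. Lifting forces tangencies

**Lemma 4.4.** *Let $\pi:Y\to\mathbb P^1$ be a cover of degree $q$. Let $r\in Y(K)$ have ramification index $e$, and put $v=\pi(r)$. Suppose that, along an infinite set of $n$, the point $x_n$ lifts and $p_n(v)=o(N_n/\log N_n)$. Then along this set*
$$\liminf\frac1{N_n}\sum_{t\in\Lambda}\Big\lfloor\frac{I_t(\Gamma_n,v)}e\Big\rfloor\ge\frac{\hat h(v)}q.$$
*In particular, if $e\ge2$, then $\liminf\tau_n(v)/N_n\ge\hat h(v)/q$.*

*Proof.* Take a regular projective model of $Y$ over $B$ on which $\pi$ is a morphism to $B\times\mathbb P^1$. Fix an integer $R$. Over each $t\in S$, blow up $R$ times in succession the point where the section $r$ meets the fiber. Call the result $\mathcal Y$.

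Let $C_n\subset\mathcal Y$ be the closure of a lift of $x_n$. It has degree $N_n$ over $B$. Since $\pi^*v-er$ is effective,
$$e\,(C_n\cdot r)_t\le I_t(\Gamma_n,v)\quad(t\in\Lambda),\qquad (C_n\cdot r)_t\le\sum_{x\in\Gamma_n}(\delta_t(x,v)-R)^+\quad(t\in S).$$
For the second bound, note that the blow-ups divide a local equation of $r$ by the $R$-th power of a uniformizer at $t$. By Lemma 2.2(2), it suffices to show, for each $R$, that
$$\liminf\,(C_n\cdot r)/N_n\ge\hat h(v)/q.\tag{4.1}$$

Fix $m\geq3$. Choose a sequence of bl-ups $\rho:\mathcal Z\to\mathcal Y$ such that $f^m\circ\pi$ becomes a morphism $\mathcal Z\to\mathbb P^1_{\mathbb C}$. Let $H$ be its fiber class divided by $qd^m$, and let $F$ be the fiber class over $B$. Both are nef, with $H^2=F^2=0$ and $H\cdot F=1$. The strict transform $\tilde C_n$ satisfies
$$H\cdot\tilde C_n=N_nh(x_{n-m})/(qd^m)\le CN_nd^{-m}.$$
The class $H+F$ is big, so some multiple of it exceeds $K_{\mathcal Z}$ by an effective $\mathbb Q$-divisor. The curves $\tilde C_n$ are distinct, so $K_{\mathcal Z}\cdot\tilde C_n\le O(N_n)$. Adjunction gives $\tilde C_n^2\ge-O(N_n)$.

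Put $D=\tilde C_n/N_n-H$, $E=\rho^*r-H$ and $b=H\cdot\rho^*r$. Then $D\cdot F=E\cdot F=0$, and
$$-D^2\le Cd^{-m}+o(1),\qquad -E^2=2b-r^2,\qquad (C_n\cdot r)/N_n\ge b+D\cdot E.$$
By the Hodge index theorem, the intersection form is negative semidefinite on $F^\perp$. With $\theta=d^{-m/2}$, this gives $|D\cdot E|\le-\theta E^2-\theta^{-1}D^2$. Therefore
$$\liminf\,(C_n\cdot r)/N_n\ge(1-2\theta)b-\theta|r^2|-C\theta.$$
Here $C$ and the self-intersection $r^2$ on $\mathcal Y$ are independent of $m$. Since $H$ is nef, $b\ge h(f^m(v))/(qd^m)$. Letting $m\to\infty$ proves (4.1). ∎

### 4.3. Growth of the degree

**Proposition 4.5.** *There is $M$ such that $N_{k+M}\ge2N_k$ for all $k$.*

*Proof.* Let $c$ be a wandering critical point, $v=f(c)$, and $\eta=\hat h(v)/2d$. Call $n$ *tame* if $p_n(v)\le N_n/\log^2N_n$.

If $N_{n+1}=N_n$, then $x_n$ lifts to the cover $f$. By Lemma 4.4 with $r=c$, every large tame $n$ with $N_{n+1}=N_n$ satisfies $\tau_n(v)\ge\eta N_n$. Fix $M>(C_0+1)/\eta+\#S$. Lemma 4.3(1) then shows:

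$(*)$ If $k$ is large and $N_{k+M}=N_k$, then more than $\#S$ of the levels $k,\dots,k+M-1$ are not tame.

*Case 1: $N_k\ge k^2$ for infinitely many $k$.* In the situation of $(*)$, two levels $n<n'$ fail to be tame at the same $t\in S$. So some $x\in\Gamma_n$ and $x'\in\Gamma_{n'}$ have $\delta_t(x,x')>N_k/\log^2N_k$. Applying $f^{n'}$ gives
$$\delta_t(f^{n'-n}(a),a)\ge N_k/\log^2N_k-C(k+M).$$
The left side is bounded, so this is impossible when $k$ is large and $N_k\ge k^2$. For such $k$ we get $N_{k+M}\ge2N_k\ge(k+M)^2$. By induction, the degree at least doubles in each subsequent block of length $M$. Enlarging $M$ gives the proposition.

*Case 2: $N_k<k^2$ for all large $k$.* The degree changes only $O(\log k)$ times in $[k,2k]$. So this interval contains $L=\lfloor N^{1/4}\rfloor$ consecutive levels with a common degree $N<4k^2$. Let $A$ be the union of these $\Gamma_n$. Its total canonical height is at most $2\hat h(a)$.

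By $(*)$, for some $t\in S$ at least $L/C$ of these levels contain a point with $\delta_t(x,v)>N/\log^2N$. These points are equally close to one another. Lemma 2.2(1) gives
$$L^2N/\log^2N\le C\,\Pi_t\le CLN\log N.$$
This is false for large $N$, so Case 2 does not occur. ∎

*Proof of Theorem 4.1.* Apply Lemma 4.3(2) with $j=\lfloor\frac12\log_dN_n\rfloor\le n/2$. By Proposition 4.5, there is $\theta>0$ such that, for every $v$,
$$\tau_n(v)+p_n(v)=O(N_n^{1-\theta}).\tag{4.2}$$
Lemma 4.4 for the identity cover gives $\sum_{t\in\Lambda}I_t(\Gamma_n,v)\ge(\hat h(v)-o(1))N_n$. The terms with $I_t\ge2$ contribute at most $2\tau_n(v)$. This proves (1).

For (2), extend $K$ so that a ramification point over the wandering branch point is rational. Infinitely many lifts would make Lemma 4.4 contradict (4.2) over this field. ∎

## 5. Woven discs and simultaneous crossings

We keep the assumptions of Section 4. For $u\in\mathbb P^1(K)$, let
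$$P_n(u)=\{t\in\Lambda:f_t^n(u(t))=a(t)\}.$$
If $f^n(u)\neq a$, then $\#P_n(u)\le\hat h(u)d^n+O(1)$.

**Theorem 5.1.** *Assume that $a$ is not symmetric. Let $u,u'\in\mathbb P^1(K)$ be wandering, with $f^n(u)\ne f^n(u')$ for all $n$. Then*
$$\#\big(P_n(u)\cap P_n(u')\big)=o(d^n).$$

### 5.1. Activity measures and local symmetries

Let $T_f$ be the relative Green current on $\Lambda\times\mathbb P^1$. It has continuous local potentials, and its slices are the maximal entropy measures $\mu_t$. The *activity measure* $\nu_u=u^*T_f$ has no atoms and satisfies $\nu_{f(u)}=d\,\nu_u$. Its total mass is $\hat h(u)$ [GV]. We extend it by zero to $B$.

A *symmetry* of $f_t$ on a disc $D$ meeting the Julia set is a univalent map $\sigma:D\to\mathbb P^1$ with $\sigma^*\mu_t=\alpha\mu_t$ for some $\alpha>0$. We use the following known results.

**Theorem 5.2.** *Suppose that $f_t$ is not postcritically finite.*

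1. (Levin [Le].) *A normal family of symmetries on $D$ with no constant limit is finite.*
2. (Dujardin–Favre–Gauthier [DFG], Ji–Xie [JX2].) *The graph of a symmetry lies in a preperiodic curve of $f_t\times f_t$.*

On a preperiodic curve, a point whose first coordinate is preperiodic has finite orbit. Such a curve therefore contains infinitely many preperiodic points. So it is defined over the algebraic closure of any field of definition of the map.

Choose a countable algebraically closed field $\mathbf k_0\subset\mathbb C$ over which $B,f,a$ are defined. Call $t\in\Lambda$ *generic* if $t\notin B(\mathbf k_0)$. There are countably many preperiodic curves of $f\times f$. For generic $t$, their specializations are all the preperiodic curves of $f_t\times f_t$. Moreover $f_t$ is not postcritically finite and $a(t)$ is not periodic. Hence, by [Ly],
$$\beta_{k,t}:=d^{-k}\sum_{x\in f_t^{-k}(a(t))}[x]\longrightarrow\mu_t.\tag{5.1}$$

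### 5.2. Inverse branches

Let $u$ be wandering. View $V_j=f^j(u)$ as a map $B\to\mathbb P^1(\mathbb C)$, of degree $\hat h(u)d^j+O(1)$. Discs in $\mathbb P^1(\mathbb C)$ are spherical, and $sD$ is the disc concentric with $D$ whose radius is multiplied by $s$.

**Lemma 5.3.** *Fix discs $D\Subset D^*$ and $z_0\in D$. Let $\iota$ range over the holomorphic inverse branches of $V_j$ on $D^*$. There are $\varepsilon_j\to0$ such that all but $o(d^j)$ branches satisfy $\operatorname{diam}\iota(D)\le\varepsilon_j$. Every weak limit of $d^{-j}\sum_\iota[\iota(z_0)]$ is at most $\nu_u$.*

*Proof.* The images of the branches are disjoint, so only boundedly many have area above any given threshold. A holomorphic disc of small area in $B$ has small diameter on compact subsets. This gives the first assertion.

Let $\xi$ be a smooth probability form supported in $D$. On $\Lambda\times\mathbb P^1$, it differs from $T_f$ by $dd^c$ of a continuous function. So $d^{-j}V_j^*\xi\to\nu_u$ on $\Lambda$. The total masses converge as well, so the convergence holds on $B$. Now use $\sum_\iota\iota_*\xi\le V_j^*\xi$. ∎

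Let $\Lambda_k$ be the cofinite subset of $\Lambda$ over which $f^{-k}(a)$ consists locally of $d^k$ disjoint holomorphic graphs, which we call *sheets*. Suppose that a branch $\iota$ has very small image near a fixed compact subset of $\Lambda_k$. Then $x\circ\iota$ is nearly constant for each sheet $x$. So the equation
$$x(\iota(z))=z\tag{5.2}$$
has at most one solution in a fixed smaller disc. It has a solution near the almost constant value whenever that value lies in the smaller disc. Each solution gives a point $\iota(z)\in P_{j+k}(u)$.

**Lemma 5.4.** *Let $\epsilon>0$. There are $r>0$ and $k_0$ with the following property. For each $k\ge k_0$ there are a compact set $\Omega\subset\Lambda_k$ and numbers $\varepsilon_j\to0$ such that, for large $j$, all but $\epsilon d^{j+k}$ points $t\in P_{j+k}(u)$ are* good. *This means that $t\in\Omega$, and that $V_j$ has an inverse branch through $t$ on the disc of radius $r$ about $V_j(t)$, with image of diameter at most $\varepsilon_j$.*

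*Proof.* We count ramified components as in [Du] and [JX1, Section 3]. Cover the sphere by discs $B_i$ of radius $r$ and center $z_i$, so that the discs $3B_i$ have overlap bounded independently of $r$. Let $(\chi_i)$ be a subordinate continuous partition of unity.

By Riemann–Hurwitz, $V_j$ has $O(d^j)$ ramification points. A component of $V_j^{-1}(3B_i)$ of degree $e\ge2$ contains at least $e/2$ of them, counted with multiplicity.

It suffices to argue along subsequences of $j$. So let $m_i$ be the limit of $d^{-j}\sum_\iota[\iota(z_i)]$, taken over the branches on $3B_i$. The preceding count and Lemma 5.3 give
$$m_i\le\nu_u,\qquad\sum_i(\nu_u-m_i)(B)\le C_1,$$
with $C_1$ independent of $r$.

Fix $\epsilon'>0$. The measures $\mu_t$ have no atoms. By (5.1), we can choose $r$ and then $k_0$ so that, for $k\ge k_0$, we have $\max_i\beta_{k,t}(\chi_i)\le\epsilon'$ outside a set of $\nu_u$-measure at most $\epsilon'$. Choose $\Omega$ with $\nu_u(B\setminus\operatorname{int}\Omega)<\epsilon'$.

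Count the solutions of (5.2) on the branches for which $\iota(2B_i)$ is small, giving a solution $z$ the weight $\chi_i(z)$. Each resulting point of $\Omega$ is good and receives total weight at most one. Therefore
$$\liminf_j d^{-j-k}\#\{\text{good points}\}\ge\sum_i\int_{\operatorname{int}\Omega}\beta_{k,t}(\chi_i)\,dm_i(t)\ge\hat h(u)-(2+C_1)\epsilon'.$$
Since $\#P_{j+k}(u)\le\hat h(u)d^{j+k}+O(1)$, the lemma follows. ∎

### 5.3. Proof of Theorem 5.1

Put $Q_n=P_n(u)\cap P_n(u')$ and $V_j'=f^j(u')$.

Suppose first that some $(V_j,V_j')$ lies on a preperiodic curve. Then all later iterates lie on a finite set of periodic curves, none of which is the diagonal. These curves do not contain $(a,a)$, so their specializations contain $(a(t),a(t))$ for only finitely many $t$. Thus $\#Q_n$ is bounded.

We may therefore assume that no $(V_j,V_j')$ lies on a preperiodic curve. Assume by contradiction that $\#Q_n\ge c\,d^n$ for infinitely many $n$, with $c>0$, and consider only these $n$.

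Choose increasing finite Galois-stable unions $Z^{(k)}$ of preperiodic curves, of degree at most $k$, which eventually contain every preperiodic curve.

**Step 1: pairs of branches.** Apply Lemma 5.4 to $u$ and $u'$, with $\epsilon=c/4$ and a common $r$. Fix a large $k$, and let $j=n-k\to\infty$. By Bézout's theorem, at most $Ckd^j+O_k(1)$ parameters satisfy $(V_j(t),V_j'(t))\in Z_t^{(k)}$. Discard these parameters, and those which are not good for both $u$ and $u'$. At least $c\,d^n/3$ points of $Q_n$ remain.

Cover the sphere by finitely many discs $D_i$ of radius $\rho r$, where $\rho$ is a small absolute constant. Let $D_i^*$ be the concentric disc of radius $r/2$. For each remaining $t$, choose $i,i'$ with $V_j(t)\in D_i$ and $V_j'(t)\in D_{i'}$. We get inverse branches $\iota$ of $V_j$ on $D_i^*$ and $\iota'$ of $V_j'$ on $D_{i'}^*$, both through $t$. We say that the pair $(\iota,\iota')$ *carries* $t$.

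Put $U=\iota(2D_i)$ and $U'=\iota'(2D_{i'})$. For $\rho$ small, Koebe's distortion theorem shows that
$$\operatorname{diam}U\le\operatorname{diam}U'\quad\Longrightarrow\quad U\subset\iota'(\tfrac12D_{i'}^*).$$

Exchange $u$ and $u'$ if necessary. Pass to an infinite set of $k$, and for each $k$ to a subsequence of $n$. We may then fix $i,i'$ so that at least $c_0d^n$ points are carried by pairs with these indices and with $\operatorname{diam}U\le\operatorname{diam}U'$. Here $c_0>0$ is independent of $k$.

In such a pair, $\iota$ determines $\iota'$. So there are at most $Cd^j$ pairs, and their sets $U$ are disjoint. By (5.2), the points carried by one pair lie on distinct sheets under $V_j$, and also under $V_j'$. In particular, each pair carries at most $d^k$ points. Hence at least $c_1d^j$ pairs each carry at least $c_1d^k$ points, with $c_1>0$ independent of $k$. Call these pairs *rich*.

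**Step 2: passage to the limit.** Write $\nu=\nu_u+\nu_{u'}$ and $\nu_{u'}=\lambda\nu$, with $0\le\lambda\le1$. Approximate $\lambda$ in $L^1(\nu)$ by continuous functions. Since the sets $U$ are disjoint and their diameters tend to zero, there are constants $\lambda_U\in[0,1]$ with $\sum_U\int_U|\lambda-\lambda_U|\,d\nu\to0$. So at least half of the rich pairs satisfy, uniformly,
$$d^j\,\big|(1-\lambda_U)\nu_{u'}-\lambda_U\nu_u\big|(U)\longrightarrow0.\tag{5.3}$$

Let $z_i$ be the center of $D_i$. Let $E_k$ be the support of a weak limit of $d^{-j}\sum[\iota(z_i)]$, summed over these pairs. Lemma 5.3 gives $\nu_u(E_k)\ge c_1/2$. Since $\nu_u$ is finite and has no atoms, some generic $t$ belongs to $E_k$ for infinitely many $k$. Fix this $t$.

For each such $k$, choose rich pairs satisfying (5.3) whose sets $U$ shrink to $t$. The univalent maps
$$\sigma=V_j'\circ\iota:2D_i\to\tfrac12D_{i'}^*$$
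have a subsequential limit $\sigma_k$. Because $T_f$ has continuous potentials,
$$d^j\iota^*\nu_u=(\iota,\mathrm{id})^*T_f\to\mu_t,\qquad d^j\iota^*\nu_{u'}=(\iota,\sigma)^*T_f\to\sigma_k^*\mu_t.$$
By (5.3), for some $\lambda_k\in[0,1]$,
$$(1-\lambda_k)\,\sigma_k^*\mu_t=\lambda_k\,\mu_t\quad\text{on }2D_i.\tag{5.4}$$

The carried points give at least $c_1d^k$ points $x\in\overline D_i\cap f_t^{-k}(a(t))$ whose images $\sigma_k(x)$ are distinct points of $f_t^{-k}(a(t))$. They satisfy
$$(x,\sigma_k(x))\notin Z_t^{(k)}.\tag{5.5}$$
Indeed, since $t$ is generic, a pair of sheets lying in $Z^{(k)}$ at $t$ lies in it identically. Such pairs were discarded in Step 1.

**Step 3: rigidity.** Let $k\to\infty$. By (5.1), we have $\mu_t(\overline D_i)\ge c_1$, and $\mu_t(\sigma_\infty(\overline D_i))\ge c_1$ for every limit $\sigma_\infty$ of the $\sigma_k$. So no limit is constant. For large $k$, both $\mu_t$ and $\sigma_k^*\mu_t$ are non-zero on $2D_i$, and (5.4) shows that $\sigma_k$ is a symmetry.

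By Theorem 5.2, there are only finitely many distinct such $\sigma_k$, and their graphs lie in finitely many preperiodic curves. These curves are contained in $Z_t^{(k)}$ for large $k$. This contradicts (5.5). ∎

## 6. Finite index: proof of Theorems 1.3 and 1.4 and Corollary 1.5

We return to the fields of Section 1. Finiteness of the index is unaffected by finite extensions of $K$. Let $\operatorname{St}(l)\subset[W]^\infty$ be the pointwise stabilizer of level $l$. For every $a$,
$$[K_{n+1}:K_n]\le|W|^{\#f^{-n}(a)}.\tag{6.1}$$
So the index is finite exactly when $[K_{n+1}:K_n]=|W|^{d^n}$ for all large $n$.

### 6.1. Necessity in Theorem 1.4

Assume that the index is finite. By (6.1), $a$ is not postcritical. Hence $G(f,a)$ is an open subgroup of $[W]^\infty$, contained in the generic group $\mathcal G'$ over $K(z)$.

Thus $\mathcal G'\supset\operatorname{St}(l)$ for some $l\ge1$. The subgroup $\mathcal G$ is normal in $\mathcal G'$ and transitive on each level. Choose $g\in\mathcal G$ moving a vertex $x$ of level $l$. If $\gamma\in[W]^\infty$ is supported on the subtree at $x$, then $\gamma g\gamma^{-1}g^{-1}\in\mathcal G$ acts on that subtree as $\gamma$. But the stabilizer of $x$ in $\mathcal G$ acts there through a copy of $\mathcal G$. Therefore $\mathcal G=[W]^\infty$.

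Suppose that $(a,a)$ lies on a non-diagonal curve $Z$ of period $p$. Extend $K$ so that $Z$ is defined over it, and choose $l$ with $G(f,a)\supset\operatorname{St}(l)$. Fix $R$ with $d^R>\deg Z$. Since $Z$ is periodic and not the diagonal, only finitely many of its points satisfy $f^R(x)=f^R(y)$.

The map induced by $(f\times f)^{pn}$ on the normalization of $Z$ has degree $d^{pn}$. Its local degrees over $(a,a)$ are bounded, because $a$ is not postcritical. So for large $n$ there is $(x,y)\in Z$ with $x,y\in f^{-pn}(a)$ and $f^R(x)\ne f^R(y)$.

The elements of $G(f,a)$ supported on the subtree at $f^R(y)$ fix $x$ and move $y$ to $d^R$ different points. All the resulting pairs lie on $Z$, which contradicts $d^R>\deg Z$. Hence $a$ is not symmetric.

### 6.2. Sufficiency in Theorem 1.4

Assume that $\mathcal G=[W]^\infty$ and that $a$ is neither postcritical nor symmetric. In particular, $a$ is not periodic.

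Some coordinate of the moduli point of $f$ is transcendental over $\mathbf k$. Complete it to a transcendence basis of $K$, and add the other basis elements to $\mathbf k$. Then replace $\mathbf k$ by its algebraic closure and $K$ by the compositum. This can only decrease $[K_n:K]$.

Descending to a countable algebraically closed constant field and then extending to $\mathbb C$ changes neither these degrees nor the hypotheses. So we may take $K=\mathbb C(B)$, with all critical points rational.

By Thurston rigidity [Mc], a non-isotrivial postcritically finite map is a flexible Lattès map. Its monodromy group at level $n$ has order at most $2d^n$, so $\mathcal G\ne[W]^\infty$. Therefore $f$ has a wandering critical point, and Sections 4 and 5 apply.

**Step 1: an open subgroup generated by inertia.** Let $O$ be the set of wandering postcritical points $w$ such that, for all $l\ge1$, the point $f^l(w)$ is not a critical value and has only one postcritical preimage.

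The postcritical set is a finite union of forward orbits, so $O$ contains all but finitely many postcritical points. It is non-empty and forward invariant. Moreover,
$$w\in O,\quad w'\text{ postcritical},\quad f^l(w')=f^l(w)\quad\Longrightarrow\quad w'=w.\tag{6.2}$$

Let $\mathcal M\subset\mathcal G$ be the closed normal subgroup generated by the inertia groups over $O$. We claim that $\mathcal M$ is open.

The quotient $\mathcal G/\mathcal M$ is topologically finitely generated, since the corresponding extension has finitely many branch points. Some $g\in\mathcal M$ moves a vertex $x$, say of level $l$. For $\gamma,\gamma'$ supported on the subtree at $x$, we have $[[\gamma,g],\gamma']=[\gamma,\gamma']$. By transitivity, $\mathcal M$ contains the commutator subgroup of $\operatorname{St}(l)$.

The abelianization of $[W]^\infty$ is a product of copies of $W^{\rm ab}$. So the image of $\operatorname{St}(l)$ in $\mathcal G/\mathcal M$ is an open abelian subgroup of finite exponent. It is finitely generated, hence finite. This proves the claim.

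Fix $m\geq1$ with $\mathcal M\supset\operatorname{St}(m-1)$.

**Step 2: the groups above deep vertices.** Let $Y$ be the Galois closure of the cover $f^{2m}$. It is geometrically connected, with group $[W]^{2m}$.

Fix a backward path $(x_k)$. If $D$ is a decomposition group at $x_k$, then $x_k$ lifts to $Y/D$. Apply Theorem 4.1(2) to the finitely many quotients of $Y$. For large $k$, the cover $Y/D$ has no wandering branch point. Thus $D$ contains the image of $\mathcal M$, and so the image of $\operatorname{St}(m)$. It follows that, for all large $k$,
$$\operatorname{Gal}\big(K(f^{-m}(x_k))/K(x_k)\big)=[W]^m.\tag{6.3}$$
In particular, $N_{k+1}=dN_k$ for large $k$.

Call a Galois orbit $\Gamma\subset f^{-k}(a)$ *unstable* if some $f^{-i}(\Gamma)$ is not a single orbit. If $k\geq1$, the image of an unstable orbit is unstable. If there were infinitely many unstable orbits, König's lemma would give a backward path through unstable orbits only. This is incompatible with $N_{k+1}=dN_k$ for large $k$.

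So finitely many backward paths meet all Galois orbits at all levels. For large $k$, (6.3) therefore holds at every vertex of level $k$, and every orbit has at least $c\,d^k$ elements, for a fixed $c>0$.

**Step 3: isolated crossings.** Let $w\in O$ be a branch point of $f^m$, and let $\Gamma$ be an orbit of large level $k$. We claim that some $t\in\Lambda$ satisfies:

(a) $I_t(\Gamma,w)=1$;

(b) $a(t)\ne f_t^i(v(t))$ for all critical values $v$ and $0\le i<k$;

(c) $a(t)\ne f_t^k(w'(t))$ for all branch points $w'\ne w$ of $f^m$.

By Theorem 4.1(1) and Step 2, at least $c'd^k$ parameters satisfy (a), for a fixed $c'>0$. They all lie in $P_k(w)$.

Preperiodic $v$ and $w'$ exclude only a fixed finite set of parameters, since $a$ is not postcritical. For wandering $w'$, (6.2) and Theorem 5.1 show that $o(d^k)$ points of $P_k(w)$ violate (c).

For (b), fix a large $L$. The indices $i\le k-L$ exclude at most $Cd^{k-L}$ parameters. For $i=k-l$ with $1\le l<L$, an excluded parameter lies in
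$$P_{k-l}(f^l(w))\cap P_{k-l}(v).$$
The point $f^l(w)\in O$ is not a critical value, so by (6.2) it differs from $v$ after any number of iterations. For wandering $v$, Theorem 5.1 bounds this intersection by $o(d^k)$. Taking $Cd^{-L}<c'/2$ proves the claim.

**Step 4: conclusion.** Consider the local monodromy around such a $t$, acting on the tree up to level $k+m$.

By (b), the vertices of level $k$ are disjoint holomorphic graphs near $t$. By (a), one of them, say $x\in\Gamma$, crosses $w$ transversely. By (b) and (c), there is no other crossing at $t$ between these graphs and the branch curves of $f^m$.

A small loop around $t$ thus gives a meridian of $w$ along the graph $x$, and a contractible loop along each other graph. Its monodromy is supported on the subtree at $x$, where it generates an inertia group over $w$.

For a vertex $x$ of level $k$, let $R_x$ be the group of elements of $\operatorname{Gal}(K_{k+m}/K)$ supported on the subtree at $x$. By (6.3), $R_x$ is a normal subgroup of $[W]^m$. By the preceding argument and Galois conjugation, it contains an inertia group over each branch point of $f^m$ in $O$.

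Hence $R_x$ contains the image of $\mathcal M$, and therefore the whole last layer $W^{d^{m-1}}$ of $[W]^m$. The groups $R_x$ have disjoint supports. Taking their product gives
$$[K_{k+m}:K_{k+m-1}]=|W|^{d^{k+m-1}}$$
for all large $k$. This completes the proof of Theorem 1.4. ∎

### 6.3. Proof of Theorem 1.3 and Corollary 1.5

*Proof of Theorem 1.3.* Extend $K$ so that Theorem 1.4 applies. If $W=S_d$, the two theorems coincide. Otherwise $\mathcal G\ne\operatorname{Aut}\mathcal T$, and the index is infinite by (6.1). ∎

*Proof of Corollary 1.5.* We use the following criterion, essentially that of [JKMT]. Suppose that $c$ is a wandering critical point such that

- $f^n(c)\ne f^l(c')$ for all critical $c'\ne c$ and $1\le l\le n$;
- the inertia of $f$ over $f(c)$ normally generates $W$.

Then $\mathcal G=[W]^\infty$. Indeed, at level $n$ the inertia over $f^n(c)$ is supported above a single vertex of level $n-1$. Its conjugates generate $W^{d^{n-1}}$.

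In (1) and the first part of (3), $W$ is transitive and generated by transpositions. So $W=S_d$ and the criterion applies. It also applies to $z^d+c$, with the critical point $0$. Wandering points are never symmetric, so (1) follows.

In (2), some critical point is wandering, since flexible Lattès maps have square degree. Suppose that $f^n(c_1)\ne f^n(c_2)$ for all $n$. If neither critical point satisfied the criterion, then both would be wandering, with relations $f^n(c_1)=f^l(c_2)$ and $f^{n'}(c_2)=f^{l'}(c_1)$, where $l<n$ and $l'<n'$. This would make $c_1$ preperiodic. So the criterion applies. Conversely, a relation $f^n(c_1)=f^n(c_2)$ makes $\mathcal G$ a proper subgroup [Pi].

For (3), it remains to see that a symmetric point of a non-isotrivial polynomial is periodic. By Medvedev–Scanlon [MS], a periodic curve is the graph, or transposed graph, of a polynomial $g$ commuting with an iterate of $f$. So $g(a)=a$ with $g\ne\mathrm{id}$. If $\deg g\ge2$, then $f$ and $g$ have a common iterate [Ri], and $a$ is periodic. If $\deg g=1$, then either $a=\infty$ or $a$ is the unique finite fixed point of $g$. In both cases $a$ is fixed by the commuting iterate. ∎
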